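\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\PP{{\mathcal P}}
\def\inter{\mathop{\rm int}\nolimits}
\def\SW{\mathop{\rm SW}\nolimits}
\def\co{\colon\thinspace}

\begin{document}
\title{Exotic Euclidean spaces as leaves of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an exotic $\R^4$ can be a leaf of a $C^\infty$ codimension-one foliation of a compact manifold. This settles a problem stated by Meni\~no Cot\'on and Schweitzer and disproves a folklore conjecture. Infinitely many diffeomorphism types occur, each of them in every closed 5-manifold. Each is also the type of all leaves but one of a real analytic foliation of $T^2\times S^3$, and the orbit space of a vector field on $\R^5$ with elementary components. The examples are periodic chains of compact 4-manifolds. Casson towers make the chains topologically standard without destroying symplectic convexity. We distinguish the examples by a set of primes extracted from Seiberg--Witten invariants.
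\end{abstract}
\maketitle

\section{Introduction}

A noncompact leaf of a foliation of a compact manifold has to accumulate somewhere, and this forces some repetition on its topology. It is an old problem to decide which manifolds occur as leaves in codimension one. Cantwell and Conlon \cite{CC} showed that every open surface does, while Ghys \cite{Gh} and Inaba, Nishimori, Takamura and Tsuchiya \cite{INTT} found 3-manifolds that do not. For 4-dimensional leaves, the smooth structure matters as well. The standard $\R^4$ is a leaf of the 5-dimensional Reeb component. However, Taubes \cite{T0} proved that the ends of certain {\em exotic} $\R^4$'s (manifolds homeomorphic but not diffeomorphic to $\R^4$) are not periodic. Using this and Taylor's invariant \cite{Ty}, Meni\~no Cot\'on and Schweitzer \cite{MS} found uncountably many exotic $\R^4$'s that are not leaves of any $C^2$ codimension-one foliation of a compact manifold. (See \cite{MS2} for further exotic nonleaves.) The introduction of \cite{MS} states the open problem of whether any exotic $\R^4$ is a leaf in a compact manifold, and records the folklore conjecture that this cannot happen for a smooth foliation. We show that it does happen, in codimension one and even in the analytic category.

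\begin{thm}\label{main}
There is an infinite family of pairwise nondiffeomorphic exotic $\R^4$'s such that for each member $R$:
\begin{itemize}
\item[a)] $T^2\times S^3$ has a real analytic codimension-one foliation in which one leaf is compact and every other leaf is diffeomorphic to $R$.
\item[b)] Every closed 5-manifold has a $C^\infty$ codimension-one foliation in which a nonempty open set is filled by leaves diffeomorphic to $R$.
\end{itemize}
In (b), any finite subfamily can be realized in a single foliation.
\end{thm}

\noindent The nonleaves of \cite{MS} contain compact subsets that cannot be repeated indefinitely. Such a leaf would have to be proper, and $C^2$ regularity would then make its end periodic. Our examples escape this argument because they embed in the standard $\R^4$, and they appear as locally dense leaves. A punctured homotopy 4-sphere is always a leaf (cf.~\cite{MS}), and some consequences of recently proposed exotic 4-spheres, including exotic universal covers, are derived conditionally in \cite{Cond}. We make no use of those proposals. Our examples cannot be obtained that way either, since a punctured homotopy sphere that embeds in $\R^4$ is standard by Mazur's swindle.

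The same manifolds arise as spaces of leaves. The product of an exotic $\R^4$ with a line is diffeomorphic to $\R^5$, so every exotic $\R^4$ is the orbit space of some vector field on $\R^5$. Arnold asked whether such a field can be given by formulas, for instance by polynomials or elementary functions (\cite{A}, cf.\ \cite[Problem~4.77]{K}). We obtain elementary functions, although we do not decide the polynomial case.

\begin{thm}\label{orbit}
Each $R$ in Theorem~\ref{main} is the orbit space of a nowhere zero vector field on $\R^5=\R_\sigma\times\R^4_y$ whose components are integer polynomials in $\cos\sigma$, $\sin\sigma$, $y_1,\dots,y_4$ and $\sqrt{1+|y|^2}$.
\end{thm}

Section~\ref{Fol} derives both theorems from the existence of suitable periodic exotic $\R^4$'s (Theorem~\ref{tool}). These are built in Section~\ref{Blocks}, using the idea behind Gompf's topological pseudoconvexity \cite{TPC}, \cite{steintop}, which goes back to \cite{Ann}. A Casson tower can be attached to a convex boundary where a smooth 2-handle cannot, and by Freedman's work \cite{F} the tower still does the topological job of the 2-handle. We make this exchange periodically, along an infinite chain of compact blocks. The topological 2-handles make the interior of the chain homeomorphic to $\R^4$, while convexity allows us to embed each finite part of the chain in a closed symplectic manifold. The chains resemble the example of Bi\v zaca and Gompf \cite{BG}, in which a periodic Casson handle is attached to a single ribbon disk complement. In ours, a disk complement recurs in every period. It carries a family of torus surgeries modeled on Gompf's infinite order corks \cite{corks}.

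Section~\ref{Inv} distinguishes the examples. Following De~Michelis and Freedman \cite{DF}, we detect the smooth structure of an open manifold by cutting and pasting it inside closed manifolds. As in the work of Fintushel, Park and Stern \cite{FPS}, a surgery on a nullhomologous torus multiplies Seiberg--Witten invariants by an integer $j$. This factor occurs once in each period, and we recover the prime divisors of $j$ from the open manifold alone. Other infinite families of exotic $\R^4$'s inside the standard one have been distinguished by Eli, Hom and Lidman \cite{EHL}, using Gadgil's end Floer homology \cite{Ga}.

Manifolds and maps are $C^\infty$ unless called topological, and corners are smoothed without comment. Homology has integer coefficients. We write $I=[0,1]$ and $S^1=\R/2\pi\Z$. Every prime is considered to divide 0.

\section{Constructing foliations and flows}\label{Fol}

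This section proves Theorems~\ref{main} and~\ref{orbit}. All of the 4-dimensional topology is contained in one tool theorem, which we prove in the subsequent sections.

\subsection{Periodic smoothings of $\R^4$}

\begin{thm}\label{tool}
There are compact, connected 4-manifolds $X_j$, $j=0,1,2,\dots$, with the following properties, where $R_j$ denotes the universal cover of $\inter X_j$.
\begin{itemize}
\item[a)] $X_j\times I$ is diffeomorphic to $S^1\times D^4$.
\item[b)] Each $R_j$ is homeomorphic to $\R^4$, and $R_0$ is diffeomorphic to it.
\item[c)] If $R_i$ and $R_j$ are diffeomorphic, then $i$ and $j$ have the same prime divisors.
\end{itemize}
\end{thm}

\noindent Thus, $R_j$ is exotic for every $j\ge1$. The family in Theorem~\ref{main} consists of the $R_j$ with $j$ prime.

By (a), the double of $X_j$ is $S^1\times S^3$, and the inclusion of either half induces a $\pi_1$-isomorphism. A circle in one half generating $\pi_1$ is homotopic, hence isotopic, to $S^1\times\{{\rm point}\}$. The other half therefore embeds in $S^1\times\R^3$, again inducing a $\pi_1$-isomorphism. It follows that both $X_j$ and $R_j$ embed in $\R^4$.

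\begin{lem}\label{graph}
Suppose $\sigma\co X_j\to S^1$ induces a $\pi_1$-isomorphism, $g\co\inter X_j\to\R$ is any function, and $c$ is irrational. Then every leaf of the closed form $d\theta+c\,d\sigma+dg$ on $\inter X_j\times S^1_\theta$ is diffeomorphic to $R_j$.
\end{lem}

\begin{proof}
Let $\pi\co R_j\to\inter X_j$ be the covering map, and lift $\sigma$ to $\tilde\sigma\co R_j\to\R$. The leaves are the images of the immersions
$$x\mapsto\bigl(\pi(x),\ \theta_0-c\,\tilde\sigma(x)-g(\pi(x))\bigr),\qquad\theta_0\in S^1.$$
A nontrivial deck transformation changes $\tilde\sigma$ by a nonzero multiple of $2\pi$. Since $c$ is irrational, these immersions are injective.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
For (a), choose $f\co S^1\times S^3\to\R$ with 0 as a regular value, such that $\{f\ge0\}$ and $\{f\le0\}$ are the two halves of the double of $X_j$. A $C^1$-small change in $f$ moves the halves by an isotopy, so we may assume $f$ is the restriction of a polynomial on $\R^2\times\R^4$. Let $\sigma$ be projection to $S^1$. On $(S^1\times S^3)\times S^1_\theta$, consider the analytic form
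$$\omega=df+f\cdot(d\theta+\sqrt2\,d\sigma).$$
It is nowhere zero, since $\omega(\partial_\theta)=f$ and 0 is a regular value. Direct computation gives $\omega\wedge d\omega=0$. The boundary of $X_j$ is connected since $H_1(X_j,\partial X_j)\cong H^3(X_j)=0$, so $\{f=0\}=\partial X_j\times S^1$ is a single compact leaf. On either side of it, $\omega/f$ has the form in Lemma~\ref{graph} with $g=\log|f|$. This proves (a).

For (b), a closed 5-manifold has Euler characteristic 0, so by Thurston \cite{Th} it has a $C^\infty$ codimension-one foliation. This has a closed transversal, since an integral curve of a transverse line field passes twice in the same direction through some flow box and can then be closed up. After traversing this curve twice and perturbing, we have an embedded transversal with trivial normal bundle. It has a neighborhood $D^4\times S^1_\theta$ in which the foliation is given by $d\theta$.

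Embed $X_j$ in $\inter D^4$. Choose $r\co D^4\to\R$ with 0 as a regular value, $X_j=\{r\ge0\}$, and $r<-1$ near $\partial D^4$. Let $u(r)=e^{-1/r^2}$, let $\chi$ be a function supported in $(-1,1)$ with $\chi(0)=1$, and choose $\sigma$ as in Lemma~\ref{graph}. Set
$$\omega=\begin{cases}\chi(r)\,dr+u(r)(d\theta+\sqrt2\,d\sigma)&\text{where } r\ge0,\\ \chi(r)\,dr+u(r)\,d\theta&\text{where } r\le0.\end{cases}$$
This form is smooth because $u$ vanishes to infinite order at 0, and it is nowhere zero. It is integrable since $\omega/u(r)$ is closed on the dense set $\{r\ne0\}$. Near the boundary it is a multiple of $d\theta$, so it extends the given foliation on the rest of the 5-manifold. Again $\partial X_j\times S^1$ is a leaf, and Lemma~\ref{graph} applies to the region it bounds. To realize several values of $j$, perform this construction in disjoint subballs of $D^4$.
\end{proof}

\subsection{Orbit spaces}

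The product structure of Theorem~\ref{tool}(a) already gives a flow on $S^1\times\R^4$ with orbit space $\inter X_j$. To obtain formulas, we need conditions on such a flow that survive approximation.

\begin{proof}[Proof of Theorem~\ref{orbit}]
With $r$ as above, let $W=\{(x,t)\in X_j\times\R\mid t^2\le r(x)\}$. This is $X_j\times I$ with its corners smoothed, and $\rho=r-t^2$ is a defining function for its boundary. If a vector field $v$ on $W$ is tangent to $\partial W$, then $v(\log\rho)$ extends smoothly over $\partial W$. Choose $\epsilon>0$ so that $r$ has no critical values in $[0,\epsilon^2]$. We seek such a field with
\begin{equation}\label{open}
v(t)>0\ \text{ where }|t|\le\epsilon,\qquad t\cdot v(\log\rho)<0\ \text{ where }|t|\ge\epsilon.
\end{equation}
Near an interior point, the unit field along the $\R$ factor satisfies \eqref{open}. Near a boundary point with $|t|>\epsilon$, use $-t\rho\,\partial_\rho$. Near a boundary point with $|t|\le\epsilon$, the functions $t$ and $\rho$ are part of a coordinate system, in which we use $\partial_t-t\rho\,\partial_\rho$. A partition of unity gives a global solution.

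Any solution $v$ has a complete flow on $\inter W$. We claim that each orbit there meets $\{t=0\}=\inter X_j$ exactly once. It does so at most once, since all crossings are transverse and in the same direction. Suppose an orbit stays in $\{t>0\}$. It cannot visit $\{0<t\le\epsilon\}$, where the backward flow decreases $t$ at a rate bounded away from 0. But then the backward flow increases $\log\rho$ at such a rate forever, although $\rho$ is bounded. The case $t<0$ is symmetric. Thus, the orbit space of $v$ on $\inter W$ is $\inter X_j$.

Now identify $W$ with the product of $S^1$ and a closed hemisphere of $S^4$. Parametrize the open hemisphere by $y\mapsto(y,1)/\langle y\rangle$, where $y\in\R^4$ and $\langle y\rangle=\sqrt{1+|y|^2}$. The five fields $\partial_\sigma$ and $\langle y\rangle\partial_{y_i}$ extend smoothly over $W$, and they form a $C^\infty(W)$-basis for the fields tangent to $\partial W$. By compactness, \eqref{open} persists under uniformly small changes of the five coefficients. The Stone--Weierstrass Theorem then lets us take the coefficients to be rational polynomials in $\cos\sigma$, $\sin\sigma$, $y_i/\langle y\rangle$ and $1/\langle y\rangle$. Lift $v$ to the universal cover $\R^5$ of $\inter W$, where its orbit space is $R_j$. Multiplying by a positive integer and a power of $\langle y\rangle$ clears the denominators without changing the orbits.
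\end{proof}

\section{Chains of blocks}\label{Blocks}

We now construct the manifolds $X_j$ and prove (a) and (b) of Theorem~\ref{tool}. The pieces generalize the stages of a Casson handle.

\subsection{Blocks and convexity}

Let $h$ denote the 2-handle $D^2\times D^2$, with attaching region $S^1\times D^2$.

\begin{de}
A {\em block} is a compact, connected, oriented 4-manifold $B$ with two disjoint, oriented, framed knots in its boundary, the {\em attaching circle} and the {\em tip}, satisfying the following condition. Adding a 2-handle along the tip yields a 4-ball, in whose boundary the attaching circle is a 0-framed unknot.
\end{de}

\noindent The framings parametrize tubular neighborhoods of the knots, the {\em attaching region} and {\em tip region}. The {\em product} $BB'$ is made by gluing the tip region of $B$ to the attaching region of $B'$, matching the framed knots and reversing the boundary orientations. In this notation, the definition says that $Bh$ is diffeomorphic to $h$ preserving attaching regions. Hence, a product of blocks is a block.

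By a {\em filling}, we mean a compact symplectic 4-manifold $(G,\omega)$ with a positive contact structure on $\partial G$, on whose planes $\omega$ is nondegenerate. The boundary may be disconnected. Stein domains are examples. A filling remains one after adding a 1-handle, or a 2-handle along a Legendrian knot with framing one less than the contact framing, and the contact structure is unchanged away from the handle \cite{W}, \cite{EH1}. Every filling embeds symplectically in a closed symplectic 4-manifold \cite{E}, \cite{Et}. The {\em twisting} of a framed Legendrian knot is its contact framing minus its given framing.

\begin{de}
A block is {\em $(a,b)$-convex} if it has an orientation-preserving embedding in a filling $G$, with its attaching and tip regions in $\partial G$, such that its attaching circle and tip are Legendrian with twisting $a$ and $b$, respectively.
\end{de}

\begin{lem}\label{glue}
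If $B$ is $(a,b)$-convex, $B'$ is $(a',b')$-convex and $b+a'\ge0$, then $BB'$ is $(a,b')$-convex.
\end{lem}

\begin{proof}
Glue the two fillings along the solid tori used for forming $BB'$. A solid torus is the union of a 0-handle and a 1-handle. The result is therefore obtained by joining the fillings with a 1-handle and then adding a 2-handle along the connected sum of the two core knots (one with reversed orientation), using the sum of their framings. The Legendrian connected sum has twisting $b+a'+1\ge1$ \cite{EH2}. After stabilizing it until its twisting is 1, we see that the union is a filling. All of this occurs away from the remaining two knots.
\end{proof}

Our first examples are structures on the Stein domain $S^1\times D^3$. We describe them by fronts running over one 1-handle as in \cite{Ann}, giving every knot the 0-framing of the diagram. Twisting is then the writhe minus the number of left cusps. The tip is a single horizontal strand lying above the rest of the diagram, so it has twisting 0. A 2-handle along it cancels the 1-handle and leaves the evident closure of the attaching circle in $S^3$. In both of the following cases, this closure is an unknot.
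\begin{itemize}
\item For $m\ge1$, the block $Q_m$ has as attaching circle the closed positive braid $\sigma_1\cdots\sigma_m$ on $m+1$ strands. It is $(m,0)$-convex.
\item The block $P$ has as attaching circle the Whitehead curve, drawn as two horizontal strands ending in a left and a right cusp that clasp with two positive crossings. It is $(1,0)$-convex.
\end{itemize}
The block $P$ is Casson's kinky handle with one positive double point \cite[Section~6.1]{GS}, so $P^6$ is a Casson tower of height 6. We use the following form of Freedman's theorem. (By \cite{CP}, height 4 would suffice.)

\begin{thm}\label{Freedman}\cite{F}
There is a topological embedding of $h$ into $P^6$ that identifies the attaching regions and otherwise avoids the boundary.
\end{thm}

\subsection{The blocks $K_j$}

We next need a family of blocks, related by torus surgery, in which one member contains a smooth 2-handle and another is convex.

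\begin{prop}\label{K}
There are blocks $K_j$, $j\ge0$, with $H_2(K_j)=0$, such that:
\begin{itemize}
\item[a)] $K_j$ is obtained from $K_0$ by regluing a copy of $T^2\times D^2$ in its interior so that the curve $\lambda+j\mu$ bounds the new normal disk, for fixed classes $\lambda,\mu\in H_1(T^2\times\partial D^2)$.
\item[b)] $K_0$ contains a smooth copy of $h$ with the same attaching region.
\item[c)] $K_1$ is $(0,b)$-convex for some integer $b$.
\end{itemize}
\end{prop}

\begin{proof}
We first construct the ambient manifolds, then locate the blocks in them. In $T^3=\R^3/\Z^3$, consider the disjoint circles
$$\ell_1=\{x_2=\tfrac12,\ x_3=\tfrac14\},\qquad\ell_2=\{x_1=\tfrac12,\ x_3=-\tfrac14\},\qquad\ell_3=\{x_1=x_2=0\}.$$
Let $E$ be the complement of open round tubes of radius $\delta=\frac1{100}$ about them, with boundary tori $\partial_1,\partial_2,\partial_3$. Let $\lambda$ and $\mu$ be the straight longitude and the meridian on $\partial_3$. Let $N_j$ be the Dehn filling of $E$ along $\lambda+j\mu$, so $\partial N_j=\partial_1\cup\partial_2$.

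We claim that $S^1_s\times N_1$ is a filling. The function $x_1+x_2$ fibers the exterior of $\ell_1\cup\ell_2$ over the circle. The curve $\ell_3$ lies in a fiber, which induces the framing $\lambda$. Surgery with slope $\lambda+\mu$ only changes the monodromy by a Dehn twist, so $N_1$ also fibers. Let $\phi$ be the closed 1-form defining this fibration. An area-preserving representative of the monodromy gives a closed 2-form $\eta_0$ that is positive on the fibers and pulls back to 0 on $\partial N_1$. Choose area forms on $\partial_1$ and $\partial_2$ whose integrals sum to 0 in the boundary orientation. They extend to a closed 2-form $\eta_1$ on $N_1$. For small $\epsilon>0$, the form
$$\omega=ds\wedge\phi+\eta_0+\epsilon\eta_1$$
is symplectic on $S^1\times N_1$ and nondegenerate on each torus $\{s\}\times\partial_i$, $i=1,2$. We orient $S^1\times N_1$ by $\omega$. In flat coordinates $(u,v)$ on $\partial_i$, the form
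$$ds+\epsilon'(\cos s\,du\pm\sin s\,dv)$$
defines a positive contact structure on $S^1\times\partial_i$ for the appropriate sign. For small $\epsilon'$, its planes are close to the tangent planes of the tori, so $\omega$ is nondegenerate on them. This proves the claim.

The characteristic foliations of the tori $\{s\}\times\partial_i$ are linear and take every slope. A closed leaf is a Legendrian knot whose contact framing is the torus framing, or equivalently the framing given by $\partial_s$. Choose levels $s_0,s_1,s_2$ such that the meridians of $\ell_2$ are Legendrian at level $s_0$, and the longitudes of $\ell_i$ are Legendrian at level $s_i$ for $i=1,2$. After translating the structure on $S^1\times\partial_1$ in $s$, we may assume the three levels are distinct.

Now let $U\subset N_0$ be the solid torus added to $E$, and set
$$H=U\cup\bigl(E\cap\{|x_3|\le\tfrac18\}\bigr).$$
The solid torus is glued to the second piece along a longitudinal annulus. Thus, $H$ has the form $I\times F$, where $F$ is the punctured torus $E\cap\{x_3=0\}$ with an external collar added, and $U$ is the product of $I$ with that collar. We choose the product structure so that $I\times\partial F$ contains a neighborhood of the circle $x_3=\frac14$ in $\partial_3$. The curves $c_1=\{x_2=\frac12\}$ and $c_2=\{x_1=\frac12\}$ in $F$ intersect once. Let $\alpha\subset F$ be the arc $\{x_2=0\}$, extended across the collar. The annuli
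\begin{align*}
C_0&=E\cap\{x_2=0,\ \tfrac18\le x_3\le\tfrac78\},\\
C_1&=\{x_2=\tfrac12,\ \tfrac18\le x_3\le\tfrac14-\delta\},\\
C_2&=\{x_1=\tfrac12,\ -\tfrac14+\delta\le x_3\le-\tfrac18\}
\end{align*}
lie in $E$ and have interiors disjoint from $H$. The first is a rectangle punctured once by $\ell_2$, and it joins $\partial(I\times\alpha)$ to a meridian of $\ell_2$. For $i=1,2$, the annulus $C_i$ joins a copy of $c_i$ in $\partial I\times F$ to a longitude of $\ell_i$. The segment
$$\beta=\{x_1=0,\ x_3=\tfrac14,\ \delta\le x_2\le\tfrac12-\delta\}$$
joins $I\times\partial F$ to $\partial_1$ and misses every $C_i$. Hence, the four annuli $\{s_i\}\times C_i$ and $S^1\times\beta$ are pairwise disjoint in $S^1\times E$. Let $G_j$ be obtained from $S^1\times N_j$ by adding 2-handles along the outer boundaries of $\{s_i\}\times C_i$ for $i=1,2$, with framing $-1$ relative to $\partial_s$. Then $G_1$ is a filling.

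Each of these two handles, together with a neighborhood of its annulus, is a 2-handle in $G_0$ attached to one end of $S^1\times H=I\times(S^1\times F)$. Since $\partial_s$ is normal to the annulus, the handle induces a $\pm1$-surgery on $\{s_i\}\times c_i\subset S^1\times F$, relative to the framing from $F$. Let $V$ be the 3-manifold obtained from $S^1\times F$ by both surgeries. We embed $I\times V$ in $G_0$ as follows. Choose thin, disjoint solid tori $\nu_i\subset S^1\times F$ containing the attaching regions in their interiors. Keep the inclusion outside the sets $I\times\nu_i$. Replace each $I\times\nu_i$ by a collar of the surgered end of its union with the handle, agreeing with the old product structure near $I\times\partial\nu_i$.

Let $K_0=I\times V$. Its attaching circle is the boundary of the disk $\{s_0\}\times I\times\alpha$, framed by $\partial_s$. This framing extends over the disk, which proves (b). Its tip is the inner boundary of $S^1\times\beta$, which lies in $I\times\partial V$ and is framed by the product structure.

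To see that $K_0$ is a block, note that $K_0h=I\times V'$, where $V'$ is $V$ with a 3-dimensional 2-handle attached along $S^1\times\{{\rm point}\}\subset\partial V$. The manifold $V$ is the mapping torus of a composite of two Dehn twists of $F$, one along each $c_i$. The corresponding open book is that of $S^3$ whose page is a plumbing of two Hopf bands with cores $c_1$ and $c_2$. Thus, $V$ is a knot exterior, and $V'$ is the 3-ball obtained from $S^3$ by deleting a neighborhood of an arc of the binding. Closing up $\alpha$ through the deleted ball gives a knot isotopic to $c_1$, which is unknotted. Hence, $\alpha$ is a trivial arc in $V'$, and $I\times\alpha$ is a standard disk in the 4-ball $I\times V'$, as required.

The core $w$ of $U$ lies in the middle level of $I\times F$, parallel to $\partial F$. Its meridian is $\lambda$, and its longitude in that level is $\mu$. Regluing a thin neighborhood of $w$ with slope $\lambda+j\mu$ changes $N_0$ to $N_j$. The product of this operation with $S^1$ changes the pair $(G_0,K_0)$ to a pair $(G_j,K_j)$, giving (a). The Dehn surgery on $H$ is undone by twisting $j$ times along the vertical annulus from $w$ to $\{1\}\times F$. Taking the product with $S^1$, we obtain a diffeomorphism $K_j\to K_0$ that is the identity near the tip region (although it moves the attaching circle). Consequently, $H_2(K_j)\cong H_2(V)=0$ and $K_jh$ is a 4-ball. Since the surgery is interior, the boundary of $K_jh$ with its framed attaching circle is the same as that of $K_0h$. Thus, $K_j$ is a block.

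Finally, enlarge $K_1\subset G_1$ by neighborhoods of $\{s_0\}\times C_0$ and $S^1\times\beta$. This adds collars to the attaching and tip regions, bringing them to $\partial G_1$. The attaching circle becomes a Legendrian meridian of $\ell_2$ framed by $\partial_s$, so its twisting is 0. A $C^0$-small isotopy makes the tip Legendrian with some twisting $b$, proving (c).
\end{proof}

\subsection{The manifolds $X_j$}

Fix $m\ge\max(1,-b)$ and define
$$B_j=K_j\,Q_m\,P^6.$$
These blocks all have the same boundary. Let $X_j$ be obtained from $B_j$ by gluing its tip region to its own attaching region.

\begin{prop}\label{B}
The blocks $B_j$ have the following properties.
\begin{itemize}
\item[a)] There is a homeomorphism $B_j\to B_0$ that is the identity on the boundary.
\item[b)] For any block $Z$, the product $ZB_0$ contains a smooth copy of $h$ that contains $Z$ and has the same attaching region.
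\item[c)] Every power $B_1^n$ is $(0,0)$-convex.
\end{itemize}
\end{prop}

\begin{proof}
Since $K_jQ_m$ is a block, its union with the topological 2-handle of Theorem~\ref{Freedman} is a topological 4-ball in $B_j$. The manifolds $B_j$ and $B_0$ agree outside the interiors of these balls. Coning the identification of their boundary spheres proves (a). By Proposition~\ref{K}(b), $ZB_0$ contains $Zh$, which proves (b). Part (c) follows from Proposition~\ref{K}(c) and repeated use of Lemma~\ref{glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tool}(a,b)]
The doubly infinite product $\cdots B_jB_jB_j\cdots$ is an infinite cyclic cover of $X_j$. When $j=0$, Proposition~\ref{B}(b) shows that each compact subset of its interior lies inside a smoothly embedded 4-ball. The interior is then a nested union of smooth balls, so it is diffeomorphic to $\R^4$ by the disk theorem. For general $j$, the interior is homeomorphic to $\R^4$ by Proposition~\ref{B}(a). In particular, it is the universal cover $R_j$, and (b) follows.

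For (a), take the product of everything with $I$. The gluing regions become neighborhoods of framed circles in the boundaries of 5-manifolds. In the boundary $S^1\times S^3$ of $P\times I$, the clasp of the Whitehead curve can be undone by an isotopy avoiding the tip. This changes the framing by an even number of twists, which is immaterial since $\pi_1({\rm SO}(3))=\Z/2$. Thus,
$$P\times I\cong(h\times I)\,\natural\,(S^1\times D^4),$$
with the attaching region in the first summand and the tip a circle $S^1\times\{{\rm point}\}$ in the second. Since $B_j=ZP$ for a block $Z$ and $Zh\cong h$, the same description holds for $B_j\times I$. When we glue the tip region to the attaching region, $h\times I$ becomes a 2-handle canceling the 1-handle of $S^1\times D^4$. What remains is a 5-ball together with the 1-handle of the boundary sum. This is orientable, so it is $S^1\times D^4$.
\end{proof}

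\section{The invariant $\PP$}\label{Inv}

It remains to distinguish the manifolds $R_j$. We embed finite chains in closed manifolds and compute the divisibility of their Seiberg--Witten invariants. We then recover the relevant primes from $R_j$ without reference to its decomposition into blocks. The section ends with two questions.

\subsection{Divisibility of Seiberg--Witten invariants}

Let $S$ be a closed, connected, oriented 4-manifold with $b_+(S)>1$. For $k\in H^2(S)$, let $\SW_S(k)$ be the sum of the Seiberg--Witten invariants of the spin$^\C$-structures with Chern class $k$. Let $d(S)\ge0$ be the greatest common divisor of these integers. We use the following facts.
\begin{itemize}
\item[(1)] If $S$ is symplectic, its canonical class has $\SW_S=\pm1$, so $d(S)=1$ \cite{T1}, \cite{T2}.
\item[(2)] If $S$ contains a smooth sphere of square $+1$, then $d(S)=0$. This is the vanishing theorem for connected sums, applied to a $\C P^2$-summand \cite[Section~2.4]{GS}.
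\item[(3)] Connected sum with a homotopy 4-sphere does not change $\SW_S$ \cite{KMT}.
\item[(4)] Remove a copy of $T^2\times D^2$ from $S$, leaving $Y$. For primitive $\gamma\in H_1(\partial Y)$, let $Y(\gamma)$ be the regluing in which $\gamma$ bounds the normal disk. For each $k\in H^2(Y)$, sum $\SW_{Y(\gamma)}$ over the classes that restrict to $k$ on $Y$ and to 0 on $T^2\times D^2$. With compatible homology orientations, this sum is a linear function of $\gamma$ \cite{MMS}.
\end{itemize}

\begin{lem}\label{linear}
Suppose $B_0$ is embedded, with either orientation, in a manifold $S_0$ as above. Let $S_j$ be obtained by replacing it with $B_j$.
\begin{itemize}
\item[a)] If a prime $p$ divides $j$, then $p$ divides $d(S_j)$ if and only if it divides $d(S_0)$.
\item[b)] If $d(S_0)=0$, then $d(S_j)=j\,d(S_1)$.
\end{itemize}
\end{lem}

\begin{proof}
The manifolds $S_j$ are homeomorphic by Proposition~\ref{B}(a), so each has $b_+>1$. By Proposition~\ref{K}(a), $S_j=Y(\lambda+j\mu)$ for a fixed $Y$. The kernel of $H^2(S_j)\to H^2(Y)$ is generated by the dual of the core torus, which vanishes since $H_2(K_j)=0$. For the same reason, every class on $S_j$ restricts to 0 on $T^2\times D^2$. Thus, each sum in (4) for $S_j$ has at most one term, and each class appears in one such sum. It follows that $d(S_j)$ is the greatest common divisor of integers $a_k+jb_k$, where $a_k$ and $b_k$ are integers independent of $j$. Both statements follow.
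\end{proof}

\begin{prop}\label{closed}
For each $n\ge1$, the block $B_1^n$ embeds in a closed 4-manifold with $b_+>1$ such that replacing it by $B_{j_1}\cdots B_{j_n}$ gives a manifold $S(j_1,\dots,j_n)$ with
$$d(S(j_1,\dots,j_n))=j_1\cdots j_n.$$
\end{prop}

\begin{proof}
By Proposition~\ref{B}(c) and Lemma~\ref{glue}, $Q_2B_1^n$ is $(2,0)$-convex. We may therefore enlarge its filling by a 2-handle along the attaching circle with framing $+1$. To ensure $b_+>1$, add two more $+1$-framed 2-handles, along Legendrian $(2,5)$-torus knots with Thurston--Bennequin invariant 2 lying in small disjoint balls away from the attaching and tip regions. Embed the resulting filling in a closed symplectic manifold $S(1,\dots,1)$. By (1), this has $d=1$.

Suppose some $j_i=0$. Proposition~\ref{B}(b), applied to $Z=Q_2B_{j_1}\cdots B_{j_{i-1}}$, shows that the attaching circle of $Q_2$ bounds a smooth disk in the chain, over which its framing extends. This disk and the core of the first added 2-handle form a sphere of square $+1$. By (2), $d=0$ in this case, whatever the other indices are. The formula now follows by applying Lemma~\ref{linear}(b) to each index in turn.
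\end{proof}

\subsection{Recovering primes from an open manifold}

Let $R$ be a smooth manifold homeomorphic to $\R^4$. A {\em surgery} $\tau$ on $R$ will mean a regluing of an embedded $T^2\times D^2$, its {\em support}, whose result $R_\tau$ is again homeomorphic to $\R^4$. If a neighborhood of the support is embedded in another manifold $S$, we can perform $\tau$ there to obtain $S_\tau$.

\begin{de}
A surgery $\tau$ is {\em inert} at a prime $p$ if its support lies in the interior of a compact 4-manifold $C\subset R$ with the following property. Whenever $C$ is embedded in a closed, connected, oriented 4-manifold $S$ with $b_+(S)>1$ and $b_+(S_\tau)>1$, the prime $p$ divides $d(S)$ if and only if it divides $d(S_\tau)$. Let $\PP(R)$ be the set of primes at which every surgery on $R$ is inert.
\end{de}

\noindent The definition involves no choices, not even an orientation of $R$, so $\PP(R)$ is a diffeomorphism invariant. The next theorem therefore implies Theorem~\ref{tool}(c), completing the proofs of Theorems~\ref{main} and~\ref{orbit}.

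\begin{thm}\label{primes}
The set $\PP(R_j)$ consists of the primes dividing $j$.
\end{thm}

\begin{proof}
Suppose $p$ divides $j$, and let $\tau$ be any surgery on $R_j$. Its support lies in the interior of a finite product $Z$ of consecutive blocks. Include the next block as well, and let $C\subset R_j$ be the copy of $ZB_j$ obtained by deleting a thin boundary collar. Given an embedding $C\subset S$ as in the definition, replace this last block by $B_0$ in each of $S$, $S_\tau$, $R_j$ and $(R_j)_\tau$. Call the results $S'$, $S'_\tau$, $R'$ and $R'_\tau$. By Proposition~\ref{B}(a), the four homeomorphism types are unchanged. By Proposition~\ref{B}(b), the support of $\tau$ now lies inside a smooth ball in $ZB_0$. Hence,
$$S'_\tau=S'\#\Sigma\qquad\text{and}\qquad R'_\tau=R'\#\Sigma$$
for some closed manifold $\Sigma$, suitably oriented. Since $R'$ and $R'_\tau$ are both contractible, $\Sigma$ is a homotopy sphere. Then $d(S')=d(S'_\tau)$ by (3). Applying Lemma~\ref{linear}(a) to both $S$ and $S_\tau$ shows that $\tau$ is inert at $p$.

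Now suppose $p$ does not divide $j$. Let $\tau$ be the regluing that changes one block of $R_j$ to $B_0$. This is a surgery by Propositions~\ref{K}(a) and~\ref{B}(a). Every compact $C\subset R_j$ containing its support lies in a finite product $B_j^n$, so it embeds in the manifold $S=S(j,\dots,j)$ of Proposition~\ref{closed}. We have $d(S)=j^n$ and $d(S_\tau)=0$. Only the second of these is divisible by $p$, so $\tau$ is not inert at $p$.
\end{proof}

Each of our leaves is determined by a compact manifold, so the construction produces only countably many diffeomorphism types. There is no evident reason for leaves in general to be so restricted.

\begin{ques}
Do uncountably many exotic $\R^4$'s occur as leaves of $C^2$ codimension-one foliations of closed 5-manifolds?
\end{ques}

\noindent In Theorem~\ref{orbit}, the trigonometric functions carry the periodicity of the chain, and our argument gives no way to remove them. This leaves the polynomial case of Arnold's question.

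\begin{ques}
Is some $R_j$ with $j\ge1$ the orbit space of a polynomial vector field on $\R^5$?
\end{ques}

\end{document}
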